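# Real algebraic surfaces close to the Miyaoka–Yau line

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the number of spherical components of a real surface with ample canonical class by $\varepsilon c_2+C(\varepsilon)(3c_2-c_1^2)$, for any $\varepsilon>0$. This is an asymptotic real counterpart of Miyaoka's bound on the number of nodes. The main tool is the Kähler–Einstein metric. It follows that, for simply connected surfaces with ample canonical class and $c_1^2/c_2$ close to $3$, neither the Comessatti upper bound on the Euler characteristic of the real part nor the classical bound on the number of its components is asymptotically sharp.

## 1. Introduction

Harnack's problem for surfaces asks how many connected components the real part $X_{\mathbb R}$ of a real surface $X$ can have. If $H_1(X;\mathbb Z_2)=0$, the Comessatti and Smith–Thom inequalities (see the survey [12]) give
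$$
\chi(X_{\mathbb R})\le h^{1,1}=\frac{5c_2-c_1^2}{6},\qquad b_0(X_{\mathbb R})\le\frac{11c_2-c_1^2}{24}. \tag{$*$}
$$
It is an old question whether these bounds are sharp, at least asymptotically. For double planes, where $c_1^2/c_2\to1/2$, they are, by a theorem of E. Brugallé [7]. For surfaces in $\mathbb P^3$, where $c_1^2/c_2\to1$, the constructions of F. Bihan [6] combined with [7] yield about $\frac38c_2$ components, against the upper bound $\frac5{12}c_2$.

We consider the question at the upper end of the range of $c_1^2/c_2$. According to X. Roulleau and G. Urzúa [21], this ratio can be arbitrarily close to $3$ even for simply connected surfaces. Two known facts suggest that new restrictions should appear there. If $c_1^2=3c_2$, a surface of general type is a ball quotient, and all components of its real part are hyperbolic, *cf.* V. Kharlamov and V. Kulikov [17]. Furthermore, the number of nodes of the canonical model is at most $\frac29(3c_2-c_1^2)$, see Y. Miyaoka [19]. This bounds the number of real spheres obtained by smoothing nodes, but it says nothing about arbitrary spherical components.

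All surfaces in the paper are compact, connected, nonsingular, and **have ample canonical class**. A *real structure* is an anti-holomorphic involution $c$, and $X_{\mathbb R}=\operatorname{Fix}c$.

### 1.1. Principal results

We prove the following two theorems (see Subsections 6.2 and 6.1, respectively).

**1.1.1. Theorem.** *For each $\varepsilon>0$ there is a constant $C(\varepsilon)$ such that, for any real surface $X$, the number of components of $X_{\mathbb R}$ homeomorphic to $S^2$ is at most*
$$\varepsilon c_2+C(\varepsilon)(3c_2-c_1^2).$$

**1.1.2. Theorem.** *For each $\varepsilon>0$ there is a constant $C(\varepsilon)$ such that, for any real surface $X$, the number of components of $X_{\mathbb R}$ of nonnegative Euler characteristic is at most*
$$\varepsilon c_2+C(\varepsilon)(3c_2-c_1^2)+4b_1(X;\mathbb Z_2).$$

A component of negative Euler characteristic has total Betti number at least $5$. Hence, Theorem 1.1.2 and the Smith–Thom inequality imply the next statement.

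**1.1.3. Corollary.** *For each $\varepsilon>0$ there is $\eta>0$ such that any real surface $X$ with $H_1(X;\mathbb Z_2)=0$ and $c_1^2\ge(3-\eta)c_2$ satisfies*
$$\chi(X_{\mathbb R})\le\varepsilon c_2,\qquad b_0(X_{\mathbb R})\le\bigl(\tfrac15+\varepsilon\bigr)c_2 .$$

Both bounds in $(*)$ are at least $c_2/3$. Thus, the sharpness question has a negative answer for all ratios close to $3$. Our constants are not effective, and we do not obtain a bound linear in $3c_2-c_1^2$ alone, see Subsection 6.3.

The real part is totally geodesic for the Kähler–Einstein metric. Hence, each component with $\chi\ge0$ meets the set where the curvature fails to be negative. We enclose this set in a domain of small topological complexity. The difficulty is that the metric may collapse, so that a set of small volume may *a priori* carry much topology. We overcome it using the estimates of J. Cheeger and G. Tian [11], a passage to a Benjamini–Schramm limit in the spirit of [1] and [2], and a Kähler argument which rules out cusps in the limit.

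### 1.2. Contents of the paper

Section 2 collects the necessary facts on Kähler–Einstein metrics. In Section 3, we show that each approximate cusp contributes a definite amount to $3c_2-c_1^2$. This is used in Section 4 to estimate the volume of the collapsed part. The domain mentioned above is constructed in Section 5, and the theorems are proved in Section 6.

## 2. Kähler–Einstein metrics

In this section, we fix the notation and derive two estimates from [11]. The letter $C$ stands for positive constants, not necessarily the same, which are universal unless a dependence is indicated.

### 2.1. The metric

By the Aubin–Yau theorem, $X$ has a unique Kähler metric $g$ with $\operatorname{Ric}=-3g$, see [5]. Let $\omega$ be its Kähler form and $W$ the anti-self-dual part of its Weyl tensor. The densities of the Euler and Pontryagin forms are
$$
\frac{12+|W|^2}{8\pi^2}\quad\text{and}\quad\frac{6-|W|^2}{4\pi^2},\tag{2.1.1}
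$$
respectively. Hence, putting $V=\operatorname{vol}X$ and $\delta=3c_2-c_1^2$, one has
$$
V=\frac{2\pi^2}9\,c_1^2>2,\qquad\int_X|W|^2=\frac{8\pi^2}3\,\delta .\tag{2.1.2}
$$
At a point where $W=0$, the curvature tensor is that of the complex hyperbolic plane $\mathbf H$ with sectional curvature in $[-2,-\frac12]$. Fix $w\in(0,1]$ so that the sectional curvature is negative wherever $|W|<w$.

By the uniqueness of $g$, any real structure is an isometry. Therefore, $X_{\mathbb R}$ is totally geodesic.

### 2.2. Volumes of balls

Put $v(x)=\operatorname{vol}B_1(x)$. For a set $S$, let $S^{+r}$ be its closed $r$-neighborhood and $N(S)$ the least number of unit balls covering $S$.

We use the following consequences of the Bishop–Gromov inequality, valid for any complete $4$-manifold with $\operatorname{Ric}=-3g$. Balls of fixed radii with centers a bounded distance apart have comparable volumes. Balls of a fixed radius centered at a $1$-separated set have bounded overlap. In particular,
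$$
N(S^{+r})\le C(r)N(S),\qquad N(S)\le C\int_{S^{+1}}\frac1v .\tag{2.2.1}
$$

Let $\tilde x$ be a lift of $x$ to the universal covering, and let $n(x,r)$ be the number of deck translations moving $\tilde x$ by at most $r$. Counting preimages, one obtains
$$n(x,r)\operatorname{vol}B_r(x)\le\operatorname{vol}B_{2r}(\tilde x),\qquad \operatorname{vol}B_r(\tilde x)\le n(x,2r)\operatorname{vol}B_r(x).$$
Thus, up to factors depending on $r$ only,
$$
n(x,r)\asymp\operatorname{vol}B_1(\tilde x)/v(x).\tag{2.2.2}
$$

### 2.3. Auxiliary statements

**2.3.1. Theorem** (Cheeger–Tian [11, Theorems 0.8 and 1.26]). *There are universal constants $e_0>0$ and $C$ with the following properties, for any closed $4$-manifold with $\operatorname{Ric}=-3g$.*

1. *If $r\le1$ and $\int_{B_r(x)}|\mathrm{Rm}|^2\le e_0$, then $|\mathrm{Rm}|\le Cr^{-2}$ on $B_{r/2}(x)$.*
2. *If $E$ is an open set such that $v(x)\le e_0$ and $\int_{B_1(x)}|\mathrm{Rm}|^2\le e_0$ for all $x\in E^{+1}$, then $\int_E|\mathrm{Rm}|^2\le C\operatorname{vol}(E^{+1}\smallsetminus E)$.*

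In our case, $C^{-1}\le|\mathrm{Rm}|^2\le C(1+|W|^2)$. For an Einstein metric, a curvature bound on a ball implies bounds on all covariant derivatives of the curvature on a smaller ball. Hence, applying (1) with a small fixed $r$, we find a universal $e_1>0$ such that

**(2.3.2)** *if $\int_{B_1(x)}|W|^2\le e_1$, then the curvature and each of its derivatives are universally bounded on a ball of a universal radius about $x$.*

**2.3.3. Lemma.** *There is a universal $a>0$ such that, for any $\nu\in(0,1]$,*

1. $N\{v\ge\nu,\ |W|\ge w\}\le C\delta/\nu$;
2. $\operatorname{vol}\{v<\nu\}\le C(\nu^aV+\delta)$.

*Proof.* Let $v(x)\ge\nu$ and $|W(x)|\ge w$. By (2.3.2), either $\int_{B_1(x)}|W|^2>e_1$, or $|W|\ge w/2$ on a ball of a universal radius. In both cases, $\int_{B_1(x)}|W|^2\ge\nu/C$. Summation over a maximal $1$-separated set of such points gives (1).

For (2), put $f(\nu)=\operatorname{vol}\{v<\nu\}$. Let $P$ be the set of points $x$ with $\int_{B_1(x)}|W|^2\ge e_2$, where $e_2$ is a small universal constant. As above, $N(P)\le C\delta$. If $\nu$ is below a universal threshold, Theorem 2.3.1(2) applies to $E=\{v<\nu\}\smallsetminus P^{+2}$. Since
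$$E^{+1}\smallsetminus E\subset\{\nu\le v<C\nu\}\cup P^{+2},$$
we obtain $f(\nu)\le C\bigl(f(C\nu)-f(\nu)\bigr)+C\delta$. Thus, $f(\nu)\le\theta f(C\nu)+\delta$ with a universal $\theta<1$, and it remains to iterate. ∎

## 3. Cusps

The goal of this section is Proposition 3.2.2, which bounds the number of regions of $X$ that resemble a complex hyperbolic cusp. The real structure is not used here.

### 3.1. Necks

The following lemma is a quantitative form of the usual argument based on the Hodge index theorem.

**3.1.1. Lemma.** *Let $X'$ be a compact connected Kähler surface split into two parts $X_0$, $X_1$ by a collar $Q=Y\times[0,1]$, where $Y$ is closed, possibly disconnected, and $\partial X_j=Y\times\{j\}$. Assume that on $Q$ one has $\omega=d\alpha$ and $|\alpha|,|dt|\le A$, where $t$ is the coordinate in $[0,1]$. Then*
$$\min(\operatorname{vol}X_0,\operatorname{vol}X_1)\le C(A)\operatorname{vol}Q.$$

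*Proof.* Put $m=\int_{X'}\omega^2$, $m_1=\int_{X_1}\omega^2$, and $n=\operatorname{vol}Q$. We can assume that $m_1\le m/2$. Let $\beta(t)$ be a fixed cutoff function. Define a closed form $\theta$ as $0$ on $X_0$, as $d(\beta\alpha)$ on $Q$, and as $\omega$ on $X_1$. Then
$$\int\theta^2=m_1+O(n),\qquad\int\theta\wedge\omega=m_1+O(n).$$
The self-dual part of the harmonic representative of $\theta$ is $\lambda\omega+\theta'$, where $\lambda=\frac1m\int\theta\wedge\omega$ and $\theta'$ is of type $(2,0)+(0,2)$. The component of $\theta$ of this type is bounded and supported in $Q$, so that $\|\theta'\|^2=O(n)$. Therefore,
$$m_1+O(n)=\int\theta^2\le\lambda^2m+\|\theta'\|^2\le\frac{m_1}2+O(n).\qquad∎$$

### 3.2. Approximate cusps

We recall the structure of complex hyperbolic cusps, see, *e.g.*, [16]. Choose a point at infinity of $\mathbf H$ and write $\mathbf H=\mathrm{Nil}\times\mathbb R$. Here, the slices are the horospheres, identified with the Heisenberg group, and $t\in\mathbb R$ is the signed distance, increasing towards the chosen point. Let $H\subset\mathrm{Nil}\rtimes U(1)$ be a discrete torsion free subgroup such that $Y=\mathrm{Nil}/H$ is compact. The image of $H$ in $U(1)$ has order dividing $12$. There are two cases:

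- if this image is nontrivial, then $b_1(Y)=0$;
- if it is trivial, then $b_1(Y)=2$, and $Y\times[1,\infty)$ is the complement of the zero section $E$ in a disk bundle $D$ over an elliptic curve. One has $E^2=-k<0$, and the $\mathrm{Nil}$-invariant holomorphic $2$-form has a simple pole along $E$.

The solvable group $\mathrm{Nil}\rtimes\mathbb R$ acts simply transitively on $\mathbf H$. Fix an invariant unitary frame $\mathfrak f$ with first vector $\partial_t$. Its covariant derivatives are bounded. The section $(\det\mathfrak f)^{12}$ always descends to $Y\times\mathbb R$, and in the second case so does $\mathfrak f$ itself.

The next definition involves universal constants $\varepsilon_0$ (small), $T$ (large), and $n_0$ (small). They are chosen in this order so as to meet the requirements that appear in Subsections 3.3 and 4.2.

**3.2.1. Definition.** An *approximate cusp* in a Riemannian $4$-manifold is an embedded copy of $Y\times[-T,1]$, with $Y$ as above, such that $Y\times[0,1]$ has hyperbolic volume $n_0$ and the induced metric differs from the hyperbolic one by less than $\varepsilon_0$ in the $C^3$-norm.

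**3.2.2. Proposition.** *A surface $X$ contains at most $C\delta$ pairwise disjoint approximate cusps.*

### 3.3. Proof of Proposition 3.2.2

Consider an approximate cusp, put $Q=Y\times[0,1]$, and identify $Y$ with $Y\times\{1\}$.

**3.3.1.** The form $\omega$ is an eigenvector of the curvature operator with eigenvalue $-3$, and this eigenvalue is simple for $\mathbf H$. Hence, on the cusp, the complex structure of $X$ is $C^1$-close to the hyperbolic one, up to conjugation. Projecting $(\det\mathfrak f)^{12}$, we obtain a unit section of $K_X^{-12}$ with bounded covariant derivative. Since the curvature of $K_X$ is a constant multiple of $\omega$, it follows that $\omega=d\alpha$ on $Q$ with $|\alpha|\le C$. Thus, Lemma 3.1.1 applies to $Q$ and to its lifts to double coverings of $X$.

If $Y$ did not separate $X$, the two lifts of $Q$ would split the double covering dual to $Y$ into two parts of volume greater than $1$. This is impossible for $n_0$ small. Hence, $Y$ separates $X$. Denote by $U_0$ the part bounded by $Y$ and not containing $Q$. The part on the other side of $Q$ contains $Y\times[-T,0]$ and has volume at least $Tn_0/2$. For $T$ large, the lemma gives
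$$\operatorname{vol}U_0\le Cn_0<Tn_0/2.\tag{3.3.2}$$

Furthermore, $H^1(U_0,Y;\mathbb Z_2)=0$. Indeed, otherwise $X$ would have a connected double covering trivial over $X\smallsetminus U_0$, and one lift of $Q$ would split it into two parts of volume greater than $1$. Consequently, with real coefficients, $b_3(U_0)=0$ and the restriction $H^1(U_0)\to H^1(Y)$ is injective.

**3.3.3.** We assert that $\int_{U_0}|W|^2>1$. (The argument compares $U_0$ with the standard filling $D$; *cf.* [20] for the symplectic fillings of $Y$.)

Assume the contrary. The boundary term in the Gauss–Bonnet formula for $U_0$ is $O(n_0)$. By (2.1.1) and (3.3.2), $|\chi(U_0)|<1$. Hence, $\chi(U_0)=0$, *i.e.*, $b_2(U_0)=b_1(U_0)-1$. In particular, $b_1(Y)\ge b_1(U_0)\ge1$, and we are in the second case of Subsection 3.2. By duality, the image of $H^2(U_0)$ in $H^2(Y)$ has dimension $2-b_1(U_0)$. This cannot exceed $b_2(U_0)$, so that $b_1(U_0)=2$.

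Consider the closed oriented manifold $Z=U_0\cup_Y(-D)$. The groups $H^1$ of both halves restrict isomorphically onto $H^1(Y)$. Therefore, $b_1(Z)=2$. Since $\chi(Z)=0$, also $b_2(Z)=2$. For a basis $x,y$ of $H^1(Z)$, the class $xy$ is nonzero on $E$ and has square zero. Hence, $\sigma(Z)=0$.

On the other hand, $3\sigma(Z)$ is the difference of the Pontryagin numbers of $U_0$ and $D$ relative to the frame $\mathfrak f|_Y$. The former is an integer which differs from the integral of the Pontryagin form (2.1.1) by a Chern–Simons term of size $O(n_0)$. Hence, it vanishes. For $D$, the relative class $c_1$ is dual to $E$ and the relative number $c_2$ equals $\chi(D)=0$. Thus, the Pontryagin number of $D$ is $E^2=-k$, and $3\sigma(Z)=k>0$, which is a contradiction.

**3.3.4.** The domains $U_0$, $U_0'$ corresponding to two disjoint approximate cusps are disjoint. Indeed, otherwise one of them would contain the boundary of the other, hence the whole other cusp, contrary to (3.3.2). The proposition follows from 3.3.3 and (2.1.2). ∎

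## 4. The thin part

A sequence of surfaces $X_i$ is called *extremal* if $\delta_i/V_i\to0$. In this section, we show that, for such a sequence, the set where $v\asymp\nu$ has relative volume $o(\nu)$. By (2.2.1), this is what is needed to cover it by few unit balls.

### 4.1. The limit

Let $\mathbb P_i$ be the distribution of the pointed manifold $(X_i,o)$, where $o$ is chosen uniformly. We regard it as a measure on the space of pointed complete Riemannian manifolds with the topology of smooth convergence on compact sets, see [1].

By Lemma 2.3.3(2), one has $\mathbb P_i\{v(o)<\nu\}\le C\nu^a+o(1)$. For each $R$, the mean value of $\int_{B_R(o)}|W|^2$ is at most $C(R)\delta_i/V_i\to0$. In view of (2.3.2), the injectivity radius estimate of [10], and the Cheeger–Gromov compactness theorem, the sequence $\mathbb P_i$ is tight. Passing to a subsequence, we assume that it converges weakly to a probability measure $\mathbb P$. Almost surely, the limit manifold is Kähler–Einstein with $W=0$. In other words, it has the form $M=\mathbf H/\Gamma$, where $\Gamma\subset PU(2,1)$ is discrete and torsion free.

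The measures $\mathbb P_i$, and hence their limit, satisfy the *mass transport principle* [1]: for any nonnegative Borel function $F$ of a manifold and two of its points,
$$
\mathbb E\int_MF(M,o,z)\,dz=\mathbb E\int_MF(M,y,o)\,dy.\tag{4.1.1}
$$

**4.1.2. Proposition.** *For each $A>1$, one has*
$$\limsup_{i\to\infty}\frac{\operatorname{vol}\{x\in X_i\mid\nu/A\le v(x)\le A\nu\}}{V_i}=o(\nu)\quad\text{as }\nu\to0 .$$

This statement is proved in Subsection 4.3.

### 4.2. Thin components

Let $\mu\le1$ be a Margulis constant for $\mathbf H$, see [4]. The *thin part* of $M=\mathbf H/\Gamma$ is the set of points whose lifts are moved by less than $\mu$ by a nontrivial element of $\Gamma$. It contains all points where $v$ is sufficiently small. Each of its components has the form $\Theta_H/H$, where $H\subset\Gamma$ is a maximal elementary subgroup and
$$\Theta_H=\{\ell_H<\mu\},\qquad\ell_H(x)=\min_{h\in H\smallsetminus1}d(x,hx).$$
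Any element of $\Gamma$ moving a point of $\Theta_H$ by less than $\mu$ belongs to $H$. We distinguish three kinds of components:

- *tubes*: $H$ is cyclic loxodromic, and the component is relatively compact;
- *cusps*: $H$ is parabolic and acts cocompactly on its horospheres;
- *wide components*: $H$ is parabolic and does not act cocompactly on its horospheres.

**4.2.1. Lemma.** *Almost surely, $M$ has no cusps.*

*Proof.* Given a cusp, choose the origin of $t$ so that $Y\times[0,1]$ has volume $n_0$. For $n_0$ small, the volume of $Y\times[-T-1,\infty)$ is so small that $Y\times[-T,\infty)\subset\Theta_H/H$. Hence, $M$ contains an approximate cusp.

The condition that the open ball $B_R(o)$ should contain an approximate cusp is open. To estimate its $\mathbb P_i$-probability, choose in $X_i$ a maximal disjoint family of approximate cusps of diameter at most $2R$. If $B_R(o)$ contains an approximate cusp, it meets a member of this family. By Proposition 3.2.2, the probability is at most $C(R)\delta_i/V_i\to0$. Thus, the $\mathbb P$-probability is zero for each $R$. ∎

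For a component $\Theta_H/H$, let $\rho$ be the distance to the axis of $H$ or the Busemann function of its fixed point. This function is convex and $H$-invariant. The *inward ray* of a point is the geodesic of steepest descent of $\rho$; in a tube, it stops at the axis. The nearest point projection onto a sublevel set of $\rho$ moves points along their inward rays and commutes with $H$. Since the curvature is less than $-\frac14$,

**(4.2.2)** *this projection contracts curves lying at a distance at least $\tau$ from the sublevel set by a factor of at least $\cosh(\tau/2)$.*

In particular, inward rays stay in $\Theta_H$, and $\ell_H$ eventually exceeds $\mu$ along each outward ray.

**4.2.3. Lemma.** *For each $B$ there is $\tau$ with the following property: if $x$ is in the thin part and $x'$ is at a distance at least $\tau$ from $x$ along its inward ray, then $v(x')\le v(x)/B$.*

*Proof.* We work in $\mathbf H$. Let $S\subset H$ be the set of elements moving $x$ by less than $\mu$. The powers of a nontrivial element of $S$ take $x$ to infinity in steps shorter than $1$. Hence, for any $m$, there are $h_1,\dots,h_m\in H$ with $4j\le d(x,h_jx)\le4j+1$. The sets $h_jS$ are pairwise disjoint, and their elements move $x$ by at most $4m+2$. By (4.2.2), they move $x'$ by at most $1$ whenever $\tau$ is large in terms of $m$. Thus, $n(x',1)\ge m\,n(x,\mu/2)$, and the statement follows from (2.2.2). ∎

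The *shadow* of a point $z$ of a thin component is the set of points of this component whose inward rays meet $B_1(z)$.

**4.2.4. Lemma.** *There is a universal $c_0>0$ such that the shadow of $z$ has volume at least $c_0$ whenever $v(z)$ is sufficiently small. For each integer $m$, this volume is at least $mc_0$ if the component is wide and $v(z)$ is sufficiently small in terms of $m$.*

*Proof.* We can assume that $B_1(z)\subset\Theta_H/H$. On an outward ray from $z$, take a point $y$ with $\ell_H(y)=\mu/2$. The ball $B_{\mu/8}(y)$ is embedded and lies in the component; let $c_0$ be its volume. Since $v(y)\ge c_0$, the distance from $z$ to $y$ tends to infinity, uniformly, as $v(z)\to0$. By (4.2.2), the projection of this ball to $\{\rho\le\rho(z)\}$ lies arbitrarily close to $z$. This proves the first statement.

In a wide component, the quotient of the horosphere through $z$ is connected and unbounded in $\mathbf H/H$. Hence, it contains points $z_1,\dots,z_m$ with $d(z,z_j)=j/2m$. Apply the same construction to each $z_j$. If $v(z)$ is small, the $j$-th ball projects into $B_{1/5m}(z_j)$. Thus, the $m$ balls are disjoint and lie in the shadow of $z$. ∎

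### 4.3. Proof of Proposition 4.1.2

Put $I=[\nu/A,A\nu]$. Since $v(o)$ is a continuous function of $(M,o)$, it suffices to show that $\mathbb P\{v(o)\in I\}=o(\nu)$.

Let $F(M,y,z)=1$ if $v(z)\in I$ and $y$ is in the shadow of $z$, and let $F=0$ otherwise. Fix $y$. If $F(M,y,z)=1$, then $z$ is within distance $1$ of a point of the inward ray of $y$ at which $\nu/CA\le v\le CA\nu$. By Lemma 4.2.3, all such points of the ray lie in a segment of length $C(A)$. Therefore,
$$\int_MF(M,y,z)\,dz\le C(A)\nu .$$

Apply (4.1.1) to the restriction of $F$ to the wide components. By Lemma 4.2.4, for each $m$ and all sufficiently small $\nu$,
$$mc_0\,\mathbb P\{v(o)\in I,\ o\text{ is in a wide component}\}\le C(A)\nu .$$
Similarly, the restriction of $F$ to the tubes gives
$$c_0\,\mathbb P\{v(o)\in I,\ o\text{ is in a tube}\}\le C(A)\nu\cdot\mathbb P\{o\text{ is in a tube on which }\inf v\le A\nu\}.$$
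The last probability tends to $0$ with $\nu$, as $\inf v>0$ on each tube. Finally, there are no cusps by Lemma 4.2.1. ∎

## 5. Cutting the surface

From now on, $X$ is real. We construct a $c$-invariant domain of small complexity outside which the curvature is negative.

### 5.1. Smooth cuts

For a closed $3$-manifold $\Sigma$, denote by $\kappa(\Sigma)$ the sum, over its components $\Sigma'$, of $1+\operatorname{rank}\pi_1(\Sigma')$. By Poincaré duality, $b_*(\Sigma;\mathbb Z_2)\le2\kappa(\Sigma)$.

The next lemma is a version of the Cheeger–Gromov chopping theorem [9]. We need to control the boundary in terms of a covering number, and therefore give a proof. The successive perturbations follow the scheme of [13].

**5.1.1. Lemma.** *Let $S\subset X$ be a closed $c$-invariant set, and put $S'=S^{+1}\smallsetminus S$. Assume that $|W|\le1$ on $(S')^{+2}$. Then there is a compact $c$-invariant domain $U$, $S\subset U\subset S^{+1}$, with smooth boundary $\Sigma\subset S'$, such that*
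$$N(\Sigma)+\kappa(\Sigma)\le CN(S'),\qquad\chi(U)\le C\bigl(\operatorname{vol}U+\delta+N(S')\bigr).$$

*Proof.* Near $S'$, the exponential maps are local diffeomorphisms on balls of a universal radius $r<1/100$, and the pulled back metrics are universally bounded together with all their derivatives. Averaging over these balls with a radial kernel commutes with $c$. It turns $1$-Lipschitz functions into smooth functions with universally bounded derivatives and changes them by at most $r$.

Let $f$ be the smoothing of $d(\cdot,S)-\frac12$. Cover the set $S''=\{\frac14\le d(\cdot,S)\le\frac34\}$ by balls $B_j$ of radius $r/2$ with $r/2$-separated centers. Choose $c$-invariant functions $\beta_j$ with universally bounded derivatives, equal to $1$ on $B_j\cup c(B_j)$ and supported in the $5r$-neighborhood of this union. The indices split into a bounded number of classes, the supports within each class being disjoint.

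By the Sard and Arzelà–Ascoli theorems, applied in the exponential charts, for each $a_1>0$ there is a universal $b=b(a_1)>0$ with the following property: for each $j$, one can find $t_j$, $|t_j|\le a_1$, such that $|f-t_j|+|\nabla f|\ge b$ on $B_j$. Replace $f$ with $f-\sum t_j\beta_j$, the sum being over the first class. Repeat this for the other classes, each time taking the perturbation small compared with the estimates already achieved. We obtain an invariant function $f$ with universally bounded derivatives, close to the original one, and such that $|f|+|\nabla f|\ge1/C$ on $S''$. Put
$$U=S^{+1/4}\cup\{x\in S''\mid f(x)\le0\}.$$

The hypersurface $\Sigma=\partial U$ has bounded second fundamental form. By the implicit function theorem in the exponential charts, it is covered by $CN(S')$ intrinsic unit balls. Hence, the boundary term in the Gauss–Bonnet formula is $O(N(S'))$, and the estimate for $\chi(U)$ follows from (2.1.1) and (2.1.2).

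The intrinsic curvature of $\Sigma$ is bounded. Choose a maximal $1$-separated set in $\Sigma$ and join its points at a distance at most $3$ by geodesics. The graph obtained has $O(N(S'))$ vertices and edges. The fundamental group of each component of $\Sigma$ is generated by the loops in this graph and by the loops of length at most $10$ based at its vertices. At each vertex, the latter loops generate a subgroup of bounded rank, by Gromov's short basis argument [14]. Thus, $\kappa(\Sigma)\le CN(S')$. ∎

### 5.2. The exceptional domain

**5.2.1. Proposition.** *Any extremal sequence of real surfaces has a subsequence $X_i$ in which there are compact $c$-invariant domains $U_i\subset X_i$ with smooth boundaries $\Sigma_i$ such that the sectional curvature is negative outside $U_i$ and*
$$\operatorname{vol}U_i+\max(\chi(U_i),0)+N(\Sigma_i)+\kappa(\Sigma_i)=o(V_i).$$

*Proof.* Take the subsequence of Subsection 4.1, and omit the index $i$. Let $C_1$ be such that $v(x)\le C_1v(y)$ whenever $d(x,y)\le2$. For a small $\nu$, put
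$$Z=\{v\ge\nu/C_1,\ |W|\ge w\},\qquad S=\{v\le\nu\}\cup Z^{+3}.$$
The curvature is negative outside $S$. Each point of $(S')^{+2}$ has $v\ge\nu/C_1$ and is not in $Z$, so that Lemma 5.1.1 applies.

One has $S'\subset\{\nu\le v\le C_1\nu\}\cup Z^{+4}$. By (2.2.1) and Lemma 2.3.3,
$$N(S')\le\frac C\nu\operatorname{vol}\{\nu/C_1\le v\le C_1^2\nu\}+\frac{C\delta}\nu,\qquad\operatorname{vol}U\le C\nu^aV+\frac{C\delta}\nu .$$
Divide by $V$ and let first $i\to\infty$ and then $\nu\to0$. By Proposition 4.1.2, both right hand sides tend to $0$. It remains to let $\nu=\nu_i$ tend to $0$ slowly enough. ∎

Since $X_{\mathbb R}$ is totally geodesic, the Gauss–Bonnet formula implies that

**(5.2.2)** *each component of the real part with $\chi\ge0$ meets $U_i$.*

## 6. Proofs of the theorems

In both proofs, we assume that the statement fails for some $\varepsilon$ and choose surfaces $X_i$ violating it with $C(\varepsilon)=i$. We write $U$ and $\Sigma$ for the domain given by Proposition 5.2.1 and its boundary, and $G$ for the closure of $X\smallsetminus U$.

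### 6.1. Proof of Theorem 1.1.2

All Betti numbers in this subsection are taken over $\mathbb Z_2$. By the Smith–Thom inequality, $b_0(X_{\mathbb R})\le c_2+4b_1(X)$. Hence, $i\delta_i\le c_2(X_i)$, and the sequence is extremal.

The Mayer–Vietoris sequence gives $b_j(U)\le b_j(\Sigma)+b_j(X)$. Therefore,
$$b_*(U)=\chi(U)+2b_1(U)+2b_3(U)\le\chi(U)+4\kappa(\Sigma)+4b_1(X).$$
By (5.2.2) and the Smith inequality for $(U,c)$, the number of components with $\chi\ge0$ is at most
$$b_0(U\cap X_{\mathbb R})\le b_*(U)\le o(c_2)+4b_1(X).$$
This contradicts the choice of $X_i$. ∎

### 6.2. Proof of Theorem 1.1.1

Spherical components are pairwise disjoint and have self-intersection $-2$. Hence, their number is at most $b_2(X)=c_2-2+4q$. One has $q\le p_g\le\frac12c_1^2+2$, so that this number is $O(c_2)$. Thus, the sequence is again extremal.

To get rid of the term $b_1$, we use $L^2$-cohomology, see [18]. Let $\pi=\pi_1(X)$, and let $\tilde X$ be the universal covering. For a subspace of $X$, the notation $H^j_{(2)}$ and $b_j^{(2)}$ refers to its full preimage in $\tilde X$, and $\dim$ is the von Neumann dimension over $\pi$. Denote by $r$ the dimension of the closure of the image of $H^1_{(2)}(X,G)\to H^1_{(2)}(X)$.

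**6.2.1. Lemma.** *One has $r\le C\bigl(\operatorname{vol}U+N(\Sigma)\bigr)$.*

*Proof.* We can assume that $b_1^{(2)}(X)>0$. Then $\pi$ is not amenable. Furthermore, by Gromov's theorem ([15], see [3, Chapter 4]), there is a proper holomorphic map $f\colon\tilde X\to\mathbb D$ with connected fibers onto the unit disk.

An $L^2$-harmonic $1$-form on $\tilde X$ is closed and is the sum of a holomorphic and an anti-holomorphic form. Their primitives are constant on the fibers. Hence, the form is a pull-back $f^*\beta$. One has $\|f^*\beta\|^2=s\|\beta\|^2$, where $s\ge2\pi/3$ is the area of a fiber. By Yau's Schwarz lemma [22], $|df|\le C$ for the hyperbolic metric on $\mathbb D$. The Bergman density of $\mathbb D$ is constant in this metric. Consequently, an orthonormal basis $\{\alpha_k\}$ of $L^2$-harmonic $1$-forms on $\tilde X$ satisfies
$$\sum_k|\alpha_k|^2\le C\quad\text{pointwise}.\tag{6.2.2}$$

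Let $\mathcal A$ be the Hilbert module of closed $L^2$-forms of degree $1$ vanishing over $G$. Since $\pi$ is not amenable, each $\xi\in\mathcal A$ decomposes as $\xi=\alpha+du$, where $\alpha$ is harmonic and $u\in L^2$ depends continuously on $\xi$. Over $G$, one has $du=-\alpha$.

Choose a maximal $1$-separated set $\{x_j\}$ in $\{3\le d(\cdot,U)\le4\}$. It has at most $CN(\Sigma)$ points. Let $\mathcal A_0\subset\mathcal A$ be the submodule defined by the vanishing of the mean values of $u$ on all balls $B_2(\gamma\tilde x_j)$, $\gamma\in\pi$. Its codimension is at most $CN(\Sigma)$.

For $\xi\in\mathcal A_0$, the Poincaré inequality [8] gives $\int u^2\le C\int|\alpha|^2$ on each of these balls. Fix $j$ and sum over $\gamma$. Each point over $B_1(x_j)$ is counted at least $n(x_j,1)$ times, and no point is counted more than $n(x_j,4)$ times. The two numbers are comparable by (2.2.2). Summing next over $j$, we obtain
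$$\int_{3\le d(\cdot,U)\le4}u^2\le C\int_{U^{+6}}|\alpha|^2,$$
both integrals being taken over the preimages in $\tilde X$.

Let $\psi$ be a $1$-Lipschitz function equal to $1$ on $U^{+3}$ and to $0$ outside $U^{+4}$. Then
$$\alpha+d\bigl((1-\psi)u\bigr)=\psi\alpha-u\,d\psi.$$
Since $\alpha$ is orthogonal to the differentials of $L^2$-functions,
$$\|\alpha\|^2\le\|\psi\alpha-u\,d\psi\|^2\le C\int_{U^{+6}}|\alpha|^2 .$$
This inequality extends to the closure of the image of $\mathcal A_0$ in the space of harmonic forms. Taking the von Neumann trace and using (6.2.2), we conclude that this closure has dimension at most
$$C\operatorname{vol}U^{+6}\le C\bigl(\operatorname{vol}U+N(\Sigma)\bigr).\qquad∎$$

We can now complete the proof. One has $b_0^{(2)}(G)\le\kappa(\Sigma)$ and $b_1^{(2)}(\Sigma)\le\kappa(\Sigma)$. Duality, excision, and the weakly exact sequences of the pairs $(X,G)$ and $(U,\Sigma)$ give
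$$b_3^{(2)}(U)=\dim H^1_{(2)}(U,\Sigma)\le r+\kappa(\Sigma),\qquad b_1^{(2)}(U)\le r+2\kappa(\Sigma).$$
Hence, by Lemma 6.2.1 and Proposition 5.2.1,
$$b_2^{(2)}(U)\le\chi(U)+2r+3\kappa(\Sigma)\le o(V_i).$$

By (5.2.2), each spherical component either meets $\Sigma$ or lies in the interior of $U$. By the Smith inequality for $(\Sigma,c)$, there are at most $2\kappa(\Sigma)$ spheres of the first kind. Each sphere of the second kind lifts to a free $\pi$-orbit of disjoint spheres, and the intersection matrix of all these lifts is $-2\cdot\mathrm{id}$. Therefore, their number is at most $b_2^{(2)}(U)$. The total number of spheres is thus $o(c_2)$, which contradicts the choice of $X_i$. ∎

### 6.3. Further remarks

The term $\varepsilon c_2$ is due to collapsing only. If $v\ge\nu$ everywhere on $X$, the proof of Proposition 5.2.1 works with $S=\{|W|\ge w\}^{+3}$, and Sections 3 and 4 are not needed. The argument of Subsection 6.2 then bounds the number of spheres by $C(3c_2-c_1^2)/\nu$.

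We do not know whether a bound $C(3c_2-c_1^2)$ holds for all real surfaces, nor whether Miyaoka's constant $\frac29$ would suffice. Since our argument is not effective, it gives no information about surfaces in $\mathbb P^3$.
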